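# Burg entropy can be accelerated: optimal rates under relative smoothness for all power kernels

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bregman gradient methods minimize a convex function that is smooth relative to a kernel $h$ at rate $1/T$. This rate cannot be improved for a worst-case kernel or, up to a logarithm, for Shannon entropy. The case of Burg entropy $-\sum_i\log x_i$, the kernel of Poisson inverse problems and D-optimal design, has been open. We show that it can be accelerated, and that its optimal dimension-free rate is $\Theta(T^{-3/2})$. Under relative strong convexity, the condition number enters with the optimal power $2/3$. More generally, we determine the optimal exponent for every power kernel. Shannon entropy is the only one whose exponent is $1$.

## 1. Introduction

A convex function $f$ is *$L$-smooth relative to $h$* if $Lh-f$ is convex [1–3]. Write $D_h(u,x)=h(u)-h(x)-\langle\nabla h(x),u-x\rangle$. After $T$ steps, the Bregman gradient method has error at most $LD_h(u,x_0)/T$ against any point $u$. Under relative $\mu$-strong convexity it needs $O((L/\mu)\log(1/\varepsilon))$ steps.

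Maddison, Paulin, Teh and Doucet [4] interpret this method as nonlinear right-preconditioning, and prove analogous rates for a left-preconditioned method. With a linear preconditioner, acceleration improves $1/T$ to $1/T^2$ and $L/\mu$ to $\sqrt{L/\mu}$. Whether nonlinear preconditioning can also be accelerated is a central question of the subject.

### Previous results

- Dragomir, Taylor, d'Aspremont and Bolte [5] proved that $1/T$ is optimal for Bregman methods when the kernel is chosen adversarially.
- Hanzely, Richtárik and Xiao [6] obtained rate $T^{-\gamma}$ for kernels with triangle scaling exponent $\gamma$. This gives no acceleration for Burg entropy. They asked for upper and lower bounds for fixed kernels.
- Later accelerated bounds [7–9] require additional geometric constants or conditions along the trajectory.
- Aguirre and Ostrovskii [10] proved an $\Omega(L/T)$ lower bound for Shannon entropy on the simplex. They name Burg entropy as the most notable open case.

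### Setting

For $p\in\mathbb R$, the *power kernel* is $h(x)=\sum_{i=1}^n\phi(x_i)$ with $\phi''(x)=x^{p-2}$. We take $\phi=-\log x$ for $p=0$ (Burg), $\phi=x\log x$ for $p=1$ (Shannon), and $\phi=x^p/(p(p-1))$ otherwise. The resulting Bregman divergences are the $\beta$-divergences.

Let $\Omega=(0,\infty)^n$ if $p\le1$, and $\Omega=[0,\infty)^n$ if $p>1$. Let $\mathcal F(L)$ be the class of $C^1$ functions $f$ on $\Omega$ such that $f$ and $Lh-f$ are convex. We minimize
$$F=f+\mu h+\psi ,$$
where $f\in\mathcal F(L)$, $\mu\ge0$, and $\psi$ is closed, convex and finite somewhere on $\Omega$. A method knows $L,\mu,\psi$. A query at $x\in\Omega$ returns $(f(x),\nabla f(x))$.

Vector inequalities are coordinatewise. The symbols $\lesssim$, $\gtrsim$ and $\asymp$ hide constants depending only on $p$.

### New results

Define
$$\gamma=\gamma(p)=\begin{cases}2-\dfrac1{2-p},&p\le1,\\[2mm] p,&1\le p\le2,\\ 2,&p\ge2.\end{cases}$$
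In particular $\gamma(0)=3/2$, and $\gamma(p)>1$ unless $p=1$.

**Theorem 1 (upper bound).** For every $p$, $T\ge2$ and $x_0\in\Omega$, an explicit method with at most $T+1$ queries returns points $y,z$ such that
$$F(y)-F(u)+\mu D_h(u,z)\lesssim \frac{L\,D_h(u,x_0)}{T^{\gamma}}\qquad\text{for all }u\in\Omega\cap\operatorname{dom}\psi .$$
For $p<1$, the method also takes a vector $w$ that dominates some feasible point, and the bound holds for $u\le w$. The constant does not depend on $w$.

Any crude upper bound on the solution serves as $w$. Each step minimizes $\psi$ plus an explicit separable convex function, and the method stores $O(n)$ numbers.

**Theorem 2 (lower bound).** For every $p\ne1$ and $T\ge1$ there are $n$ and $D>0$ with the following property. For every deterministic method with $T$ queries and output $\hat x$, there are $f\in\mathcal F(L)$ and $u\in\Omega$ with
$$D_h(u,\mathbf 1)\le D,\qquad f(\hat x)-f(u)\gtrsim LD/T^{\gamma}.$$
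For $p=1$ this holds with an extra factor $1/\log(T+1)$. For $p\le2$ we can take $\sum_iu_i=n$, so the bound also holds on the simplex.

**Corollary 3.** Let $0<\mu\le L$, and let $x^*\in\Omega$ minimize $F$ (with $x^*\le w$ if $p<1$). Then $O_p((L/\mu)^{1/\gamma}\log(2/\varepsilon))$ queries give
$$F(y)-F(x^*)+\mu D_h(x^*,z)\le\varepsilon\mu D_h(x^*,x_0),\qquad 0<\varepsilon<1.$$
No deterministic method achieves a smaller exponent of $L/\mu$.

For Burg entropy, $D_h$ is scale invariant, so its size is a separate parameter. We determine the dependence on it up to logarithms.

**Theorem 4 (Burg entropy, all regimes).** Let $p=0$, $\mu=0$ and $\kappa=LD/\varepsilon\ge2$. A point with error at most $\varepsilon$ against every $u$ with $D_h(u,x_0)\le D$ can be found with
$$\min\Big\{O(\kappa^{2/3}),\ \big(\kappa^{1/2}+(\kappa D)^{1/3}\big)\operatorname{polylog}(n\kappa)\Big\}$$
queries. Conversely, for all $T\ge1$ and $D>0$, in a dimension polynomial in $T$ and $1+D$, every deterministic $T$-query method has worst-case error
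$$\gtrsim L\min\Big\{\frac D{T^{3/2}},\ \frac D{T^2}+\frac{D^2}{T^3}\Big\}.$$

**Example.** The Poisson and D-optimal design objectives belong to $\mathcal F(L)$ for $p=0$ [2, 3]. On the unit simplex take $w=\mathbf 1$, $x_0=\mathbf 1/n$ and $u=(1-\delta)x^*+\delta x_0$. Then $D_h(u,x_0)\le n\log(1/\delta)$. Theorem 1 reduces the Bregman gradient count $\tilde O(Ln/\varepsilon)$ to $\tilde O((Ln/\varepsilon)^{2/3})$.

**Scope.** The upper rate for $1\le p\le2$ also follows from [6]. The lower bound at $p=1$ is essentially that of [10], and the exponent at $p=2$ is classical. To my knowledge the other results are new. Relative smoothness is assumed on all of $\Omega$, and the lower bounds are for deterministic methods. The left-preconditioned class of [4] is not treated.

## 2. Two standard facts

By scaling, we take $L=1$ in the upper bounds. Let $\ell_y(x)=f(y)+\langle\nabla f(y),x-y\rangle$. The inequalities $\ell_y(x+v)\le f(x+v)\le\ell_x(x+v)+D_h(x+v,x)$ give
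$$\langle\nabla f(y)-\nabla f(x),v\rangle\le D_f(x,y)+D_h(x+v,x).\tag{1}$$

Next, suppose that $z^+\in\Omega$ minimizes $J+D_\omega(\cdot,z)$, where $\omega$ is convex and differentiable and $J-\nu h$ is convex. First-order optimality gives the *three-point inequality*
$$J(z^+)+D_\omega(z^+,z)+D_\omega(u,z^+)+\nu D_h(u,z^+)\le J(u)+D_\omega(u,z).\tag{2}$$

Sections 3 and 4 use the weights
$$A_t=\alpha t^3,\qquad a_t=A_t-A_{t-1},\qquad \theta_t=a_t/A_t\in[1/t,3/t],$$
with $a_0=0$ and $\alpha>0$ chosen later. Terms multiplied by $A_0$ are zero. For scalars we write
$$\mathcal D_s(u,z)=D_\phi(u+s,z+s)=\int_z^u(u-\xi)(\xi+s)^{p-2}\,d\xi .$$

## 3. Acceleration for $p<1$

The method follows the optimistic, or gradient-extrapolation, view of acceleration [11, 12]. It has two further ingredients. The regularizer contains a shifted copy of the kernel, which controls the coordinates below the shift. On the other coordinates, two disagreeing lower models of $f$ are combined into a model better than their average. The gain pays for the prediction error.

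Put $q=2-p>1$ and
$$\chi(x)=-\phi'(x)=\frac{x^{1-q}}{q-1},\qquad \eta=8^{-q}\min\{1,q-1\},\qquad K=\frac{56\cdot3^q}{\eta}.$$
Then $\eta\le(q-1)/(4q)$ and $2^{q-1}\eta\le1/4$. Also
$$D_\phi(x+v,x)\le2^{q-1}v^2x^{-q}\qquad\text{if }|v|\le x/2.\tag{3}$$

### 3.1 Lower models

Let $W=\{z:0<z\le w\}$. Query $\nabla f(w)$ and move the linear function $\langle\nabla f(w),\cdot\rangle$ from $f$ to $\psi$. We may thus assume $\nabla f(w)=0$. Let $\Psi=\mu h+\psi$ on $W$, and $\Psi=+\infty$ elsewhere.

In (1), let $v$ tend to infinity along the $i$th positive axis. Since $\phi'(\infty)=0$, we get $\partial_if(y)-\partial_if(x)\le\chi(x_i)$. Taking either point equal to $w$ gives
$$-\chi(x_i)\le\partial_if(x)\le\chi(w_i)\qquad(x\in\Omega).\tag{4}$$
In particular, $h-f$ is nonincreasing in each coordinate.

Define the *truncated tangent*
$$\Lambda_y(u)=\ell_y(0)+\sum_i\int_0^{u_i}\max\{\partial_if(y),-\chi(\xi)\}\,d\xi .$$
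It is separable, convex and differentiable. By (4),
$$|\partial_i\Lambda_y(u)|\le\chi(u_i)\qquad(u\in W).\tag{5}$$

**Lemma 5.** $\ell_y\le\Lambda_y\le f$ on $\Omega$.

*Proof.* The first inequality is immediate. Define $\zeta_i$ by $\chi(\zeta_i)=-\partial_if(y)$, with $\zeta_i=\infty$ if $\partial_if(y)\ge0$. Let $u'=\min(u,\zeta)$. Since $h-f$ is nonincreasing,
$$\Lambda_y(u)=\ell_y(u')+h(u)-h(u')\le h(u)-(h-f)(u')\le f(u).\qquad\square$$

**Lemma 6 (mixing).** Let $m,m'\le f$ be separable functions on $\Omega$, and let $z\in\Omega$. Suppose that for each $i$ in a set $I$, both functions are affine in coordinate $i$, with slopes differing by $\delta_i$, where $|\delta_i|\le2\chi(z_i)$. Then
$$\tfrac12(m+m')+B\le f,\qquad\text{where}\quad B(u)=\frac\eta4\sum_{i\in I}\delta_i^2\big(z_i^q+qz_i^{q-1}(u_i-z_i)\big).$$

*Proof.* Fix $u$, and take $\delta_i=\partial_i(m-m')$. Let $N_i$ be the positive part of $z_i^q+qz_i^{q-1}(u_i-z_i)$. Then $N_i\le u_i^q$ and $N_i\le qz_i^{q-1}u_i$.

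Put $v_i=\eta\delta_iN_i$ for $i\in I$, and $v_i=0$ otherwise. Then $|v_i|\le2\eta qu_i/(q-1)\le u_i/2$. Convexity of $h-f$ and (3) give
$$\begin{aligned}f(u)&\ge\tfrac12\big(m(u+v)+m'(u-v)\big)-\tfrac12\big(D_h(u+v,u)+D_h(u-v,u)\big)\\&\ge\tfrac12(m+m')(u)+\sum_{i\in I}\big(\tfrac\eta2-2^{q-1}\eta^2\big)\delta_i^2N_i .\end{aligned}$$
The last sum is at least $B(u)$. $\square$

### 3.2 The method

Set
$$b=3K\alpha T^2,\qquad R_t=(T^2/t)^{1/q},\qquad \epsilon_t=\frac{4qb}t\Big(\frac{R_t}2\Big)^{1-q}.$$
Then $b\ge Ka_t$ for $t\le T$, and
$$\sum_{t=1}^T\epsilon_t\lesssim\alpha T^{2/q}\sum_{t=1}^Tt^{-1/q}\lesssim\alpha T^{1+1/q}.$$
Choose the largest $\alpha\le1$ with $\sum_{t\le T}\epsilon_t\le1$. Then $A_T\gtrsim T^{2-1/q}=T^\gamma$. Let
$$c_t=2+\mu A_t-\sum_{j=1}^t\epsilon_j\ \ge\ 1+\mu A_t,\qquad \beta_t=a_{t-1}/2 .$$

Start with $y_0=z_0=x_0$, $E_0=0$, $\omega_0=2h$ and $s_0=+\infty$. Write $\Lambda_t=\Lambda_{y_t}$. For $t=1,\dots,T$, do the following.

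1. Compute
$$z_t=\arg\min_z\big\{a_t(\Lambda_{t-1}+\Psi)(z)+E_{t-1}(z)+D_{\omega_{t-1}}(z,z_{t-1})\big\}.$$
Let $\lambda_{t-1}$ be the affine tangent of $\Lambda_{t-1}$ at $z_t$.

2. Set
$$y_t=(1-\theta_t)y_{t-1}+\theta_tz_t,\qquad s_t=\min(s_{t-1},R_ty_t),\qquad \omega_t=c_th+b\,h(\cdot+s_t).$$

3. Query $y_t$, and let $I_t=\{i:z_{t,i}>s_{t,i}\}$. Obtain $\tilde\Lambda_t$ from $\Lambda_t$ by linearizing the coordinates in $I_t$ at $z_t$. Let $B_t$ be the function given by Lemma 6 for $\tilde\Lambda_t,\lambda_{t-1},z_t,I_t$. Set
$$M_t=\tfrac12(\tilde\Lambda_t+\lambda_{t-1})+B_t,\qquad E_t=(a_t-\beta_t)\Lambda_t+2\beta_tM_t-(a_t+\beta_t)\lambda_{t-1}.$$

Return $y_T$ and $z_T$. Step 3 at $t=T$ is needed only in the analysis, so there are $T+1$ queries, including those at $w$ and $x_0$.

Lemma 6 applies by (5), so $M_t\le f$. The functions $M_t$ and $E_t$ are convex. The minimum in step 1 is attained on the compact box $[0,w]$, and the minimizer lies in $W$ because $\phi'(0+)=-\infty$.

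### 3.3 Analysis

**Lemma 7 (changing the regularizer).** For $1\le t\le T$ and $u\in\Omega$,
$$D_{\omega_t}(u,z_t)\le D_{\omega_{t-1}}(u,z_t)+\mu a_tD_h(u,z_t).$$

*Proof.* Work in one coordinate. With the convention $\mathcal D_\infty=0$, we must show
$$b(\mathcal D_{s_t}-\mathcal D_{s_{t-1}})(u,z_t)\le\epsilon_tD_\phi(u,z_t).$$
The quantity $\mathcal D_s$ is nonincreasing in $s$. The divergence $D_\phi$ is homogeneous of degree $2-q$ and convex in its first argument. Hence, for $s\ge Rz$,
$$\mathcal D_s(u,z)\le(1+R)^{2-q}D_\phi\Big(\frac{u+Rz}{1+R},z\Big)\le R^{1-q}D_\phi(u,z).\tag{6}$$
This settles $t=1$, where $s_1=R_1z_1$.

For $t\ge2$ we may assume $s_t<s_{t-1}$. Then $s_t=R_ty_t<R_{t-1}y_{t-1}$, so $y_{t-1}\ge(1-1/t)^{1/q}y_t\ge(1-\theta_t)y_t$. It follows that
$$\theta_tz_t=y_t-(1-\theta_t)y_{t-1}\le2\theta_ty_t,$$
and therefore $s_t\ge(R_t/2)z_t$.

Since $y_t\ge(1-1/t)^3y_{t-1}$ and $s_{t-1}\le R_{t-1}y_{t-1}$, we also have
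$$(s_t/s_{t-1})^q\ge(1-1/t)^{1+3q}\ge1-4q/t.$$
The integral formula gives $\mathcal D_{s_{t-1}}\ge(s_t/s_{t-1})^q\mathcal D_{s_t}$. Thus $\mathcal D_{s_t}-\mathcal D_{s_{t-1}}\le(4q/t)\mathcal D_{s_t}$. Now apply (6) with $R=R_t/2$. $\square$

**Lemma 8 (one step).** For $2\le t\le T$ and every $v\in W$,
$$A_tF(y_t)-A_{t-1}F(y_{t-1})\le a_t(\lambda_{t-1}+\Psi)(z_t)+E_t(v)+bD_h(v+s_t,z_t+s_t).$$
For $t=1$ the same holds with the last term replaced by $D_h(v,z_1)+D_h(z_1,z_0)$.

*Proof.* Expand the affine function $\ell_{y_t}$ at $y_t=(1-\theta_t)y_{t-1}+\theta_tz_t$. Using $\ell_{y_t}\le\Lambda_t$ and convexity of $\Psi$, we get
$$A_tF(y_t)-A_{t-1}F(y_{t-1})\le a_t(\Lambda_t+\Psi)(z_t)-A_{t-1}D_f(y_{t-1},y_t).\tag{7}$$

For $t=1$ we have $y_1=z_1$, $a_1\le1$ and $E_1=a_1(\Lambda_1-\lambda_0)$. The claim follows from
$$(\Lambda_1-\lambda_0)(z_1)\le(f-\ell_{z_0})(z_1)\le D_h(z_1,z_0),$$
$$(\lambda_0-\Lambda_1)(v)\le(f-\ell_{z_1})(v)\le D_h(v,z_1).$$

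Now let $t\ge2$ and $d=\nabla f(y_t)-\nabla f(y_{t-1})$. Both points lie in $W$, and $y_t\ge y_{t-1}/8$. So (4) gives $|d_i|\le2\cdot8^{q-1}\chi(y_{t-1,i})$. Apply (1) at $x=y_{t-1}$ with displacement $(\eta d_iy_{t-1,i}^q)_i$, which is small enough for (3). This gives
$$D_f(y_{t-1},y_t)\ge\frac\eta2\sum_id_i^2y_{t-1,i}^q.\tag{8}$$

By the definition of $E_t$,
$$a_t(\Lambda_t-\lambda_{t-1})(z_t)-E_t(v)=E_t(z_t)-E_t(v)-a_{t-1}B_t(z_t).$$
The right side is a sum of coordinate terms $e_i$. Fix $i$, and write $a=a_t$, $z=z_{t,i}$, $s=s_{t,i}$ and $v=v_i$. By (7) and (8), it suffices to prove
$$e_i\le b\mathcal D_s(v,z)+\tfrac\eta2A_{t-1}d_i^2y_{t-1,i}^q.\tag{9}$$

Let $\rho=\max(z,s)$. Split $|v-z|=r_1+r_2$, where $r_1=|\min(v,2\rho)-z|$ and $r_2=(v-2\rho)_+$. On $(0,2\rho]$, the function $\mathcal D_s(\cdot,z)$ has second derivative at least $(3\rho)^{-q}$. Its slope beyond $2\rho$ is therefore at least $\rho(3\rho)^{-q}=3^{-q}(q-1)\chi(\rho)$. Since $b\ge Ka$,
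$$b\mathcal D_s(v,z)\ge\tfrac b2(3\rho)^{-q}r_1^2+4a\chi(\rho)r_2.\tag{10}$$
Let $G$ and $G^-$ be the $i$th partial derivatives of $\Lambda_t$ and $\Lambda_{t-1}$.

*Case $z>s$.* Put $\delta=G(z)-G^-(z)$, so $|\delta|\le2\chi(z)$. The $i$th summand of $E_t$ is convex. Its slope at $z$ is $a\delta+a_{t-1}\eta q\delta^2z^{q-1}/4$, which has absolute value at most $2a|\delta|$. Since $a_{t-1}\ge a/7$,
$$e_i\le2a|\delta|r_1+4a\chi(\rho)r_2-\tfrac\eta{28}a\delta^2z^q .$$
Subtracting (10) and maximizing over $r_1$ gives
$$e_i-b\mathcal D_s(v,z)\le\Big(\frac{2\cdot3^q}K-\frac\eta{28}\Big)a\delta^2z^q=0 .$$

*Case $z\le s$.* Since $G^-$ is nondecreasing,
$$e_i=-a\int_z^v\big(G(\xi)-G^-(z)\big)d\xi\le-a\int_z^v\big(G(\xi)-G^-(\xi)\big)d\xi .$$
We have $|G(\xi)-G^-(\xi)|\le\min\{|d_i|,2\chi(\xi)\}$ for $\xi\le w_i$. Hence $e_i\le a|d_i|r_1+2a\chi(\rho)r_2$, and (10) gives
$$e_i-b\mathcal D_s(v,z)\le\frac{3^qa^2d_i^2s^q}{2b}.$$
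Finally, $s\le R_{t-1}y_{t-1,i}$ and
$$\frac{a^2R_{t-1}^q}b\le\frac{3\alpha t^4}{K(t-1)}\le\frac{48A_{t-1}}K .$$
Since $24\cdot3^q/K\le\eta/2$, inequality (9) follows. $\square$

**Proof of Theorem 1 for $p<1$.** Fix $u\in W\cap\operatorname{dom}\psi$. Put $\lambda_T=\Lambda_T$, $\bar E_0=0$ and
$$\bar E_t=(a_t-\beta_t)\lambda_t+2\beta_tM_t-(a_t+\beta_t)\lambda_{t-1}.$$

A minimizer of a sum of convex functions remains a minimizer when a differentiable summand is replaced by its tangent there. So we may replace $\Lambda_t$ by $\lambda_t$, and $E_t$ by $\bar E_t$, in the problem defining $z_{t+1}$. Note that $\bar E_t(z_{t+1})=E_t(z_{t+1})$. By (2) and Lemma 7, for $0\le t<T$,
$$\begin{aligned}&a_{t+1}(\lambda_t+\Psi)(z_{t+1})+E_t(z_{t+1})+D_{\omega_t}(z_{t+1},z_t)\\&\qquad\le a_{t+1}(\lambda_t+\Psi)(u)+\bar E_t(u)+D_{\omega_t}(u,z_t)-D_{\omega_{t+1}}(u,z_{t+1}).\end{aligned}$$

Sum Lemma 8 over $t$, with $v=z_{t+1}$ for $t<T$ and $v=u$ for $t=T$. Insert the last display, using $c_t\ge1$. This gives
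$$A_TF(y_T)+c_TD_h(u,z_T)\le2D_h(u,x_0)+A_T\Psi(u)+\sum_{t=1}^T(a_t\lambda_{t-1}+\bar E_t)(u).$$
Since $\beta_1=0$, the final sum is the value at $u$ of
$$\sum_{t=1}^{T-1}\frac{a_t-a_{t-1}}2\lambda_t+(a_T-\beta_T)\lambda_T+\sum_{t=2}^T2\beta_tM_t .$$
This is a nonnegative combination of minorants of $f$, with total weight $A_T$. Therefore
$$A_T\big(F(y_T)-F(u)\big)+c_TD_h(u,z_T)\le2D_h(u,x_0).$$
Divide by $A_T\gtrsim T^\gamma$ and use $c_T\ge\mu A_T$. $\square$

## 4. The upper bound for $p\ge1$

Let $\Psi=\mu h+\psi$ and $z_0=x_0$. We use the Auslender–Teboulle scheme [13] with varying regularizers:
$$\begin{aligned}y_t&=(1-\theta_t)x_{t-1}+\theta_tz_{t-1},\\ z_t&=\arg\min_{z\in\Omega}\{a_t(\ell_{y_t}+\Psi)(z)+D_{\omega_{t-1}}(z,z_{t-1})\},\\ x_t&=(1-\theta_t)x_{t-1}+\theta_tz_t .\end{aligned}$$
The output is $(x_T,z_T)$. The minimizers exist because $h$ grows superlinearly and, for $p=1$, has infinite slope at the boundary. Suppose that
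$$A_tD_h(x_t,y_t)\le D_{\omega_{t-1}}(z_t,z_{t-1}).\tag{11}$$
Then $f(x_t)\le\ell_{y_t}(x_t)+D_h(x_t,y_t)$, convexity and (2) give
$$\begin{aligned}&A_t(F(x_t)-F(u))+D_{\omega_{t-1}}(u,z_t)+\mu a_tD_h(u,z_t)\\&\qquad\le A_{t-1}(F(x_{t-1})-F(u))+D_{\omega_{t-1}}(u,z_{t-1}).\end{aligned}\tag{12}$$

**The case $1\le p\le2$**, as in [6]. Here $\phi''((1-\theta)x+\theta\xi)\le\theta^{p-2}\phi''(\xi)$, so $D_h(x_t,y_t)\le\theta_t^pD_h(z_t,z_{t-1})$. Take $\alpha=T^{p-3}/9$ and $\omega_t=(1+\mu A_t)h$. Then (11) holds, (12) telescopes, and $A_T=T^p/9$.

**The case $p>2$.** Take
$$\omega_t=(2+\mu A_t-t/T)\,h+9\alpha(t+1)\,h(\cdot+x_t).$$
Condition (11) holds because $A_t\theta_t^2\le9\alpha t$ and $\phi''((1-\theta)x+\theta\xi)\le\phi''(x+\xi)$.

It remains to bound the change of regularizer. For $m\in\{p-2,p-3\}$ we have $m>-1$, and homogeneity and compactness give
$$\int_z^u(u-\xi)\xi^m\,d\xi\asymp(u-z)^2(u+z)^m\qquad(u,z\ge0,\ u+z>0).\tag{13}$$
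Work in one coordinate. From (13) we get $|u-z|^p\lesssim D_\phi(u,z)$. Using $x_t\le u+|x_t-u|$ and Young's inequality, we also get
$$\mathcal D_{x_t}(u,z_t)\lesssim D_\phi(u,z_t)+|x_t-u|^p.$$

The difference $\mathcal D_{x_t}-\mathcal D_{x_{t-1}}$ is positive only if $x_{t-1}<x_t\le z_t$. In that case $x_t-x_{t-1}\le3z_t/t$. By (13), $\partial_s\mathcal D_s(u,z_t)\lesssim(u-z_t)^2(u+z_t)^{p-3}$ for $0\le s\le z_t$. Hence
$$t(\mathcal D_{x_t}-\mathcal D_{x_{t-1}})(u,z_t)\lesssim D_\phi(u,z_t).$$

Jensen's inequality and $3j^2\sum_{t\ge j}t^{-3}\le5$ give
$$\sum_{t=1}^T\|x_t-u\|_p^p\le5\sum_{j=1}^T\|z_j-u\|_p^p\lesssim\sum_{j=1}^TD_h(u,z_j).$$
Combining these bounds, for some $C=C(p)\ge1$,
$$\sum_{t=1}^T\big(D_{\omega_t}-D_{\omega_{t-1}}-\mu a_tD_h\big)(u,z_t)\le\Big(C\alpha-\frac1T\Big)\sum_{t=1}^TD_h(u,z_t).$$
Take $\alpha=1/(CT)$, so that $A_T=T^2/C$. Summing (12) gives
$$A_T(F(x_T)-F(u))+\mu A_TD_h(u,z_T)\le D_{\omega_0}(u,x_0).$$
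The right side is $\lesssim D_h(u,x_0)$ by (13). This completes the proof of Theorem 1. $\square$

## 5. Lower bounds

We construct functions in $\mathcal F(C_p)$, where $C_p$ depends only on $p$. Multiplying by $L/C_p$ gives the stated results.

### 5.1 A hidden chain

Chains of adaptively chosen coordinates with offsets are used in [10, 14]. We add a smoothing width that depends on position, and a term that hides the chain from queries whose unused coordinates are all large.

**Proposition 9.** Let $p\le2$, $m=\max\{1,2-p\}$ and $N=T+1$. Suppose
$$X\ge64,\qquad0<c\le\min\{X^{1-m},X/(64N)\},\qquad n\ge20NX .$$
For every deterministic $T$-query method there are $f\in\mathcal F(C_p)$ and $u$ with $\sum_iu_i=n$ such that
$$f(\hat x)-f(u)\ge cX/32,\qquad D_h(u,\mathbf 1)\lesssim ND_\phi(3X,1),\qquad f(\mathbf 1)-\inf f\le cX .$$

*Proof.* **Links.** Let $r(x)=c(1+x^m)/(2m3^{m-1})$ on $[0,3X]$, continued by its tangent beyond $3X$. Then $r$ is convex, $0\le r'\le1/2$ and $r(0)\le1/2$. So $x-r(x)$ is increasing and at least $(x-1)/2$. Put $\delta=r(2)\le2c$, and define
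$$P(x,\tau)=\max_{0\le\pi\le1}\big\{\pi(\tau-x)+(\pi-\pi^2/2)\,r(x)\big\}.$$
This function is nonnegative, differentiable, jointly convex and nondecreasing in $\tau$. It vanishes for $\tau\le x-r(x)$, and $\partial_\tau P=1$ for $\tau\ge x$.

The maximizer $\pi$ is $1+(\tau-x)/r(x)$, clipped to $[0,1]$. Thus $\partial_xP=-\pi+(\pi-\pi^2/2)r'$ is locally Lipschitz for $x>0$. Almost everywhere,
$$\partial_x^2P\le\frac{r''}2+\frac{(1-(1-\pi)r')^2}r\le\frac{r''}2+\frac1r .$$

If $\tau\le X$, then $P=0$ for $x\ge3X$. For $x<3X$ we have $c/r\lesssim1/(1+x^m)\le x^{p-2}$. If $m=1$ then $r''=0$. Otherwise $cr''\lesssim x^{-m}(x/X)^{2m-2}\lesssim x^{p-2}$. Hence
$$c\,\partial_x^2P(x,\tau)\lesssim\phi''(x)\qquad(\tau\le X).\tag{14}$$

**The hiding term.** Let $U(x)=\frac1n\sum_i(2-x_i)_+^2\in[0,4]$ and
$$Q(x,\tau)=\frac{(XU(x)-\tau)_+^2}{8X}+\frac X2\Big(\frac1n\sum_ix_i-1\Big),\qquad0\le\tau\le X.$$
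This function is jointly convex, and $-1\le\partial_\tau Q\le0$. Since $\|\nabla U\|^2\le16/n$, almost everywhere
$$\nabla_x^2Q\preceq(6X/n)\operatorname{diag}(1_{x_i<2})\preceq C_p\nabla^2h(x).\tag{15}$$
The gradient of $Q(\cdot,0)$ vanishes at $\mathbf 1$, where its value is $X/8$. Therefore
$$Q(x,\tau)\ge X/8-\tau.\tag{16}$$

**The functions.** For distinct indices $j_1,\dots,j_N$, let
$$f_k(x)=c\min_{0\le\tau\le X}\Big\{Q(x,\tau)+\sum_{l\le k}P(x_{j_l},\tau-l\delta)\Big\},\qquad f=f_N.$$
Each $f_k$ is convex, as a partial minimum of a jointly convex function. By (14) and (15), $C_ph-f_k$ is a supremum of convex functions for a suitable $C_p$.

At each point, $f_k$ is touched from above by a differentiable function. Being convex, it is therefore $C^1$. For $p>1$ the function $r$ is affine, and this argument applies on the open set $(-1,\infty)^n\supset\Omega$. Thus $f_k\in\mathcal F(C_p)$.

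**The adversary.** Treat the output as query $N$. At the $k$th query $x$, let $j_k$ minimize $x_j$ over the unused indices, and answer using $f_k$. Let $\tau$ be the smallest minimizer in the definition of $f_k(x)$. Every later index will satisfy $x_{j_l}\ge x_{j_k}$. There are two cases.

- Suppose $x_{j_k}\le2$. The expression being minimized is nondecreasing in $\tau$ beyond $x_{j_k}+k\delta$, so $\tau\le x_{j_k}+k\delta$. For $l>k$,
$$\tau-l\delta\le x_{j_k}-r(x_{j_k})\le x_{j_l}-r(x_{j_l}).$$
- Suppose $x_{j_k}>2$. Then $XU(x)\le4NX/n\le1/5$. So $\tau\le1/5\le x_{j_l}-r(x_{j_l})$ for $l>k$.

In both cases all later links vanish at $(x,\tau)$, so $f(x)=f_k(x)$. Since $f\ge f_k$, the gradients also agree. All answers are therefore consistent with $f$.

In both cases $\tau\le2+N\delta\le X/16$. By (16), $f(\hat x)\ge cX/16$.

**The comparator.** Let $u_{j_l}=3X$ for all $l$, and let the other coordinates equal $1-\nu$, where
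$$\nu=\frac{N(3X-1)}{n-N}<\frac16 .$$
Then $\sum_iu_i=n$ and $U(u)\le(7/6)^2<3/2$. At $\tau=X$ all links vanish, so $f(u)\le cX/32$. Also
$$D_h(u,\mathbf 1)\lesssim ND_\phi(3X,1)+(n-N)\nu^2\lesssim ND_\phi(3X,1),$$
since $(n-N)\nu\le3NX$ and $D_\phi(3X,1)\gtrsim X$. Finally, $f(\mathbf 1)\le cX/8$ and $f\ge-cX/2$. $\square$

### 5.2 Embedding the Euclidean lower bound

We use the following classical result [15, 16]. Let $\rho>0$. In a suitable dimension $n=O(T)$, for every deterministic $T$-query method there is a convex $g:\mathbb R^n\to\mathbb R$ with $1$-Lipschitz gradient and a minimizer $u$ with $\|u-\mathbf 1\|_2\le\rho$, on which the error is at least a universal constant times $\rho^2/T^2$.

**Proposition 10.** For every $p$ there is $\rho_p>0$ such that the following holds for $0<\rho\le\rho_p$. For every deterministic $T$-query method, in dimension $O(T)$, there is $f\in\mathcal F(C_p)$ with a minimizer $u$ such that
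$$f(\hat x)-f(u)\gtrsim\rho^2/T^2,\qquad D_h(u,\mathbf 1)\lesssim\rho^2,\qquad f(\mathbf 1)-f(u)\le\rho^2 .$$

*Proof.* Given $g$ as above, use one extra query to normalize $g(\mathbf 1)=0$. Write $\sigma=\|x-\mathbf 1\|_2$. Then $|g|\le\rho^2+\sigma^2$ and $\|\nabla g\|\le\rho+\sigma$.

On the ball $\sigma\le1/2$ we have $\nabla^2h\asymp I$. Choose constants $M,M'$ with $2\sigma^2\le MD_h(x,\mathbf 1)\le M'\sigma^2$ on this ball. Put
$$V=MD_h(\cdot,\mathbf 1)-(M'+3)\rho^2,\qquad\rho_p=\frac1{4\sqrt{M'+5}} .$$
Let $S(t)$ equal $0$, $(1+t)^2/4$ and $t$ on $(-\infty,-1]$, $[-1,1]$ and $[1,\infty)$, respectively. Define
$$f=V+\rho^2S\big((g-V)/\rho^2\big)$$
on the ball, and $f=V$ outside it.

Then $f=g$ for $\sigma\le\rho$, and $f=V$ for $\sigma\ge\rho\sqrt{M'+5}$. The latter radius is at most $1/4$. Within that radius, almost everywhere,
$$\nabla^2f=(1-S')\nabla^2V+S'\nabla^2g+\rho^{-2}S''\,\nabla(g-V)\nabla(g-V)^\top .$$
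This matrix is positive semidefinite with norm $\lesssim1$. So $f\in\mathcal F(C_p)$.

On the ball $f\ge g$, and outside it $f>0=g(\mathbf 1)$. Hence $u$ minimizes $f$. A query to $f$ can be simulated by one query to $g$, and an output outside the ball can be replaced by $\mathbf 1$. The classical bound now applies. $\square$

### 5.3 Consequences

**Proof of Theorem 2.** For $p>2$, use Proposition 10. For $p\le2$, use Proposition 9 with $X=64N^{1/m}$ and $c=X^{1-m}$. Up to constants, we obtain:

| Range | Error | $D$ | Error$/D$ |
|---|---|---|---|
| $p<1$ | $X^{2-m}$ | $NX$ | $N^{-(2-1/m)}$ |
| $p=1$ | $N$ | $N^2\log N$ | $1/(N\log N)$ |
| $1<p\le2$ | $N$ | $N^{1+p}$ | $N^{-p}$ |

These are the claimed rates. $\square$

**Proof of Corollary 3.** Apply Theorem 1 with $u=x^*$, taking $T\asymp(L/\mu)^{1/\gamma}$ large enough that the bound is at most $\mu D_h(x^*,x_0)/2$. Restart from $z$. Each restart halves the divergence, which gives the upper bound.

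For optimality, let $\Delta$ be the error bound in Theorem 2, and put $\mu=\Delta/(2D)$. Add the known function $\mu D_h(\cdot,\mathbf 1)$ to the hard instances. The error after $T$ queries is still at least $\Delta/2$. By Propositions 9 and 10,
$$\mu D_h(x^*,\mathbf 1)\le f(\mathbf 1)-\inf f\lesssim T^2\Delta .$$
So $T$ queries do not suffice for some $\varepsilon\asymp T^{-2}$, although $L/\mu\lesssim T^\gamma\log(T+1)$. Letting $T\to\infty$ rules out every exponent below $1/\gamma$. $\square$

## 6. Proof of Theorem 4

### 6.1 Lower bound

Each of Propositions 9 and 10 gives a winning strategy for an adversary in a game of finite length and perfect information. Run independent adversaries on $k$ disjoint blocks of coordinates, and add their functions. This preserves $L$, and multiplies both the error bound and the divergence bound by $k$.

Applying this to Proposition 10, with $k\asymp1+D$ and $\rho^2\asymp D/k$, gives error $\gtrsim D/T^2$. This suffices when $D\lesssim T$.

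Otherwise, let $C_0$ be such that the divergence in Proposition 9 is at most $C_0NX$. We may assume $D\ge64C_0N$. Take
$$X=\min\Big\{\frac D{C_0N},\,64\sqrt N\Big\},\qquad c=\frac X{4096N},\qquad k=\Big\lfloor\frac D{C_0NX}\Big\rfloor .$$
The total divergence is at most $D$. The total error is
$$\gtrsim\frac{DX}{N^2}\asymp\min\Big\{\frac{D^2}{T^3},\frac D{T^{3/2}}\Big\}.$$
The larger of the two error bounds is at least a constant times the claimed one.

### 6.2 Upper bound

The set $\mathcal K=\{z:D_h(z,x_0)\le D\}$ is compact, so Theorem 1 gives the bound $O(\kappa^{2/3})$. The second bound matters only when $D\le\kappa$, which we now assume.

We combine a level method with a Steiner-type center [17]. This combination was introduced for mismatched norms in [18–20]. Here the center also carries a barrier, which keeps the local geometry under control. The method uses exact Gaussian integrals, and we claim only its query complexity.

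**Admissible points.** Let $u$ minimize $F$ on $\mathcal K$. We may assume $F(u)<\infty$. Define
$$H(x)=\sum_{i:\,x_i<u_i}D_\phi(u_i,x_i)\le D_h(u,x).$$
Differentiating twice shows that $H$ is convex. Call $x\in\mathcal K\cap\operatorname{dom}\psi$ *admissible* if $H(x)\le2D$. The admissible points form a convex set.

For a universal constant $C$ and $B=CD$, every admissible $\bar x$ allows a decomposition
$$u/\bar x=\mathbf 1+v+v',\qquad\|v\|_2^2\le B,\qquad\|v'\|_1\le B,\tag{17}$$
where division is coordinatewise. To see this, put $u_i/\bar x_i-1$ into $v'$ if it exceeds $1$, and into $v$ otherwise. The coordinates with $u_i\ge\bar x_i$ contribute $O(H(\bar x))$. For the others,
$$v_i^2\le\min\{1,\log^2(u_i/\bar x_i)\}\lesssim D_\phi(u_i,x_{0,i})+D_\phi(\bar x_i,x_{0,i}),$$
because $e^s-1-s\gtrsim\min\{1,s^2\}$.

By (2), the minimizer $\bar x_0$ of $\ell_{x_0}+\psi+D_h(\cdot,x_0)$ on $\mathcal K$ satisfies
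$$F(\bar x_0)-F(u)+D_h(u,\bar x_0)\le D.$$
So $\bar x_0$ is admissible, and $F(u)$ lies in a known interval of length $D$.

**Centers.** Fix an admissible $\bar x$. Let $S_0\supseteq\dots\supseteq S_N\ni u$ be closed convex subsets of $\mathcal K\cap\operatorname{dom}\psi$. For a standard Gaussian vector $g$, minimize
$$J_g(z,v,v')=D_h(z,x_0)+\sigma\big(\|v\|_2^2-\langle g,v'\rangle\big)$$
subject to
$$z\in S_t,\qquad z/\bar x=\mathbf 1+v+v',\qquad\|v\|_2^2\le B,\qquad\|v'\|_1\le B.$$
This problem is feasible by (17). Denote its value by $V_t(g)$ and its unique minimizer by $(z_t(g),v_t(g),v_t'(g))$. Let $z_t,v_t,v_t'$ be the expectations. Then $z_t\in S_t$.

The oscillation of $J_g$ on the feasible set is at most $Z=D+\sigma B(1+2\|g\|_\infty)$. Choose $\sigma\asymp(\log2n)^{-1/2}$ so that $(\mathbb EZ^2)^{1/2}\le2D$. First-order optimality gives, for every feasible triple,
$$J_g(z,v,v')-V_t(g)\ge D_h(z,z_t(g))+\sigma\|v-v_t(g)\|_2^2.\tag{18}$$
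Taking $z=u$ and using Jensen's inequality gives $H(z_t)\le2D$. So every $z_t$ is admissible.

Next, apply (18) to the minimizer at time $t+1$. Summing over $t$ and using Jensen's inequality,
$$\sum_{t<N}\|v_{t+1}-v_t\|_2^2\le2D/\sigma .$$

The function $V_t$ is Lipschitz, with gradient $-\sigma v_t'(g)$ almost everywhere. Gaussian integration by parts gives $\sigma v_t'=-\mathbb E[gV_t(g)]$. Let $e_t$ be a unit vector in the direction of $v_t'-v_{t+1}'$. These vectors are deterministic, and $V_{t+1}\ge V_t$. Hence
$$\begin{aligned}\sigma\sum_{t<N}\|v_{t+1}'-v_t'\|_2&=\mathbb E\sum_{t<N}\langle e_t,g\rangle(V_{t+1}-V_t)\\&\le\mathbb E\Big[Z\max_t|\langle e_t,g\rangle|\Big]\lesssim D\sqrt{\log2N}.\end{aligned}$$
By Markov's inequality, at least half of the indices $t<N$ satisfy
$$\Big\|\frac{z_{t+1}-z_t}{\bar x}\Big\|_2^2\le\Gamma:=C'\log(2n)\log(2N)\Big(\frac DN+\frac{D^2}{N^2}\Big),\tag{19}$$
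where $C'$ is universal.

**One phase.** Suppose we are given a level $\tau\ge F(u)$. Start with $x=\bar x$, $\theta=1/(2N)$ and
$$S_0=\{z\in\mathcal K:\ell_{\bar x}(z)+\psi(z)\le\tau\}.$$
For $t=0,\dots,N-1$, query $y=(1-\theta)x+\theta z_t$ and set
$$S_{t+1}=\{z\in S_t:\ell_y(z)+\psi(z)\le\tau\}.$$
If (19) holds, replace $x$ by $x^+=(1-\theta)x+\theta z_{t+1}$. Otherwise keep $x$.

Every $S_t$ contains $u$, so $x$ remains admissible. Also $x^+,y\ge(1-\theta)^N\bar x\ge\bar x/2$. An accepted step therefore has $D_h(x^+,y)\le2\theta^2\Gamma$, and
$$F(x^+)-\tau\le(1-\theta)(F(x)-\tau)+2\theta^2\Gamma .$$
At least $N/2$ steps are accepted. So the phase ends with
$$F(x)-\tau\le e^{-1/4}(F(\bar x)-\tau)_++\Gamma/N .$$

**Conclusion.** Choose $N=(\kappa^{1/2}+(\kappa D)^{1/3})\operatorname{polylog}(n\kappa)$ so that $\Gamma/N\le\varepsilon/20$. Starting from $\bar x_0$, a run of $O(\log\kappa)$ phases gives $F(x)\le\tau+\varepsilon/2$ whenever $\tau\ge F(u)$.

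If a run fails to reach this value, or meets an infeasible center problem, then $\tau<F(u)$. Bisection over the initial interval therefore finds a point with error at most $\varepsilon$ after $O(\log\kappa)$ runs. $\square$
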